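\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmax}{argmax}

\begin{document}

\title{The standard simplex at small noise and the threshold of nearly satisfiable Unique Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m_k$ be the expected maximum of $k$ independent standard Gaussians, and let $X,Y$ be independent standard Gaussian vectors in $\R^n$. It is proved that every partition of $\R^n$ into $k$ sets of equal Gaussian measure separates $X$ from $X\cos t+Y\sin t$ with probability at least
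\[
\Big(1-C\big(t\sqrt{\log k}\big)^a\Big)\frac{m_kt}{\sqrt\pi},
\]
where $C,a>0$ are universal constants. For the standard simplex partition this probability is at most $m_kt/\sqrt\pi$. Thus the Standard Simplex Conjecture holds asymptotically at small noise, uniformly in $k$ and $n$. Together with a new rounding algorithm, this gives the sharp approximation threshold of nearly satisfiable Unique Games for every alphabet size $k$. Assuming the Unique Games Conjecture, the least fraction of violated constraints that can be guaranteed in polynomial time on $(1-\e)$-satisfiable instances is
\[
(1+o(1))\,m_k\sqrt{\frac{2k\e}{\pi(k-1)}}\qquad\text{as }\e\log k\to0 .
\]
For large $k$ this is $\sqrt2$ times the lower bound of Khot, Kindler, Mossel and O'Donnell.
\end{abstract}

\maketitle

\section{Introduction}

Write $[k]=\{1,\ldots,k\}$, and let $\gamma_n$ be the standard Gaussian measure on $\R^n$. We regard a partition of $\R^n$ into $k$ measurable sets as a function $f:\R^n\to[k]$, and call it \emph{balanced} if each set has measure $1/k$. Its noise sensitivity at angle $t\in[0,\pi/2]$ is
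\[
R_f(t)=\P\big[f(X)\ne f(X\cos t+Y\sin t)\big],
\]
where $X,Y$ are independent with law $\gamma_n$. The \emph{standard simplex partition} of $\R^k$ is $x\mapsto\argmax_i x_i$. For $k\ge2$ put
\[
m_k=\int_{\R^k}\max_ix_i\,d\gamma_k(x),\qquad \beta_k=\frac{m_k}{\sqrt\pi},\qquad c_k=\beta_k\sqrt{\frac{2k}{k-1}},
\]
so that $1/\pi\le\beta_k\le\sqrt{\log k}$. The letters $C,c,a$ stand for positive universal constants that may change between occurrences.

Our geometric result says that whenever the standard simplex has small noise sensitivity, no balanced partition improves on it by more than a lower order term.

\begin{theorem}[Geometric formulation]\label{thm:main}
For all $k\ge2$, $n\ge1$ and $t\in(0,\pi/2]$, every balanced partition $f:\R^n\to[k]$ satisfies
\begin{equation}\label{eq:main}
R_f(t)\ge\big(1-C(\beta_kt)^a\big)\beta_kt .
\end{equation}
The standard simplex partition satisfies $R_f(t)\le\beta_kt$.
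\end{theorem}

The Standard Simplex Conjecture of Isaksson and Mossel~\cite{IM} asserts that the standard simplex minimizes $R_f(t)$ exactly among balanced partitions. For $k=2$ this is Borell's theorem~\cite{Bor}. For $k=3$ it was proved for small $\cos t$ by Heilman and Tarter~\cite{HT}, and for $\cos t\le2/5$ by Heilman~\cite{Hei1}. The analogous statement for unequal measures is false~\cite{HMN}.

Each endpoint of $[0,\pi/2]$ carries a well known extremal problem. The derivative of $R_f$ at $\pi/2$ is the sum of the squared lengths of the Gaussian moments of the sets. This is the quantity in the Propeller Conjecture of Khot and Naor~\cite{KN}, which was proved in $\R^3$ by Heilman, Jagannath and Naor~\cite{HJN} and recently in all dimensions~\cite{OAI1,Hei2}. The derivative at $0$ is proportional to the Gaussian perimeter, whose minimizers were determined by Milman and Neeman~\cite{MN}. Their theorem describes the limit $t\to0$ for a fixed partition. In Theorem~\ref{thm:main} the partition, the dimension and the number of sets may all depend on $t$. The bound previously available in this generality comes from applying Borell's theorem to each set separately, and for large $k$ it is smaller than~\eqref{eq:main} by a factor of $\sqrt2$.

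By the invariance principle, Theorem~\ref{thm:main} gives an asymptotic form of the Plurality is Stablest Conjecture~\cite{KKMO,IM} for any number of candidates. Suppose that $N$ voters choose independently and uniformly from $[k]$, and that each vote is then resampled with probability $1-\rho$, where $\rho\in[0,1)$. Let $p=p(k,\rho)$ be the limit as $N\to\infty$ of the probability that the plurality winner changes.

\begin{theorem}[Voting formulation]\label{thm:vote}
For every $\delta>0$ there is $\tau=\tau(k,\rho,\delta)>0$ with the following property. If a rule $F:[k]^N\to[k]$ elects each candidate with probability $1/k$ and all its influences are at most $\tau$, then its winner changes with probability at least $(1-Cp^a)p-\delta$.
\end{theorem}

Our principal application is to approximation algorithms. An instance of \emph{Unique Games} with alphabet $[k]$ is a probability distribution over constraints $\pi(x_u)=x_v$, where $x_u,x_v$ are $[k]$-valued variables and $\pi$ is a permutation of $[k]$. The value of an assignment is the probability that it satisfies a random constraint. The value of the instance is the largest value of an assignment. The special case of constraints $x_u-x_v\equiv b\pmod k$ is called Max-2Lin$(k)$.

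Khot's Unique Games Conjecture (UGC)~\cite{Khot} states that for every $\eta>0$, over a large enough alphabet, it is NP-hard to tell value at least $1-\eta$ from value at most $\eta$. A proof has recently been announced~\cite{OAI2}. Granting it, part~(ii) below is unconditional.

\begin{theorem}[The threshold of Unique Games]\label{thm:UG}
Let $k\ge2$ and $\e\in(0,1)$.
\begin{itemize}
\item[(i)] There is a randomized algorithm, running in time polynomial in $k$ and the size of the input, that given a Unique Games instance with alphabet $[k]$ and value at least $1-\e$ finds an assignment of expected value at least
\[
1-\big(1+C\e^{1/6}\big)c_k\sqrt\e .
\]
\item[(ii)] Assume the UGC, and suppose that $\e\log k\le c$. Then it is NP-hard to distinguish instances of Max-2Lin$(k)$ of value at least $1-\e$ from instances of value at most
\[
1-\big(1-C(\e\log k)^a\big)c_k\sqrt\e .
\]
\end{itemize}
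\end{theorem}

Here $c_2=2/\pi$, $c_3=3\sqrt3/(2\pi)$, $c_4\approx0.948$, and $c_k\sim2\sqrt{(\log k)/\pi}$ as $k\to\infty$. The case $k=2$ is due to~\cite{GW1,KKMO,MOO}, and the algorithmic half for Max-2Lin$(3)$ can be read from~\cite{GW2}. For general $k$ only the order of magnitude was known. Charikar, Makarychev and Makarychev~\cite{CMM} gave an algorithm that violates an $O(\sqrt{\e\log k})$ fraction of the constraints. Khot, Kindler, Mossel and O'Donnell~\cite{KKMO} proved a lower bound of $(1+o(1))\sqrt{(2/\pi)\e\log k}$ for large $k$. Raghavendra's theorem~\cite{Rag} provides an optimal algorithm for each fixed $k$, but does not evaluate its performance. Theorem~\ref{thm:UG} identifies the constant. It also shows that, to first order, arbitrary permutations are no harder than linear equations.

Theorem~\ref{thm:main} is proved by smoothing the partition, rounding it to a partition of small perimeter, and applying~\cite{MN}. For two sets such a rounding is lossless, as shown by Neeman~\cite{Nee}, whose choice of thresholds we use. For more sets there is a loss wherever three of them meet, as in the multiway cut problem~\cite{CKR}. We use the exponential clocks of~\cite{BNS} and bound the loss by the probability that three nearby points get three different labels. The main new step is a small configuration of points which shows that this probability is controlled by the defect in the subadditivity of $R_f$. Subadditivity itself was exploited by Kindler, Kirshner and O'Donnell~\cite{KKO}. Since the defects telescope across scales, the loss is negligible at most scales.

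The algorithm applies the rounding of Frieze and Jerrum~\cite{FJ} to a random level set of the lengths of the semidefinite programming vectors. Treating labels according to these lengths goes back to~\cite{CMM}, and the level is chosen by correlated sampling as in~\cite{KT}. The analysis adapts the interpolation argument of Pisier~\cite{Pis} and Ledoux~\cite{Led}.

We do not prove the exact Standard Simplex Conjecture for any new value of $t$. The exponent $a$ that we obtain is small, and our lower bounds say nothing new when $\e\log k$ is large.

Section~\ref{sec:overview} deduces~\eqref{eq:main} from two estimates, which are proved in Section~\ref{sec:estimates}. Section~\ref{sec:alg} contains the algorithm and the upper bound in Theorem~\ref{thm:main}. Section~\ref{sec:hard} proves Theorem~\ref{thm:vote} and the hardness result, and Section~\ref{sec:junction} comments on the error term.

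\section{An overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

For $k=2$, Borell's theorem gives $R_f(t)\ge t/\pi=\beta_2t$. So fix $k\ge3$ and a balanced partition $f$, and write $R=R_f$ and $\beta=\beta_k$.

The Hermite expansion expresses $R(t)$ as $\sum_jw_j(1-\cos^jt)$ with $w_j\ge0$, so $R$ is continuous and nondecreasing. A union bound along the points $X\cos(is/m)+Y\sin(is/m)$, $0\le i\le m$, gives $R(s)\le mR(s/m)$. Taking $m=\lceil s/t\rceil$, we get
\begin{equation}\label{eq:sub}
R(s)\le\Big(\frac st+1\Big)R(t)\qquad(0<s,t\le\pi/2).
\end{equation}

Let $G_0,G_1,G_2,G_3$ be independent with law $\gamma_n$, and set
\begin{equation}\label{eq:triple}
X_l=\sqrt{\cos s}\,G_0+\sqrt{1-\cos s}\,G_l\qquad(l=1,2,3).
\end{equation}
Then $R(s)=\P[f(X_1)\ne f(X_2)]$. Define
\[
Q(s)=\P\big[f(X_1),f(X_2),f(X_3)\text{ are distinct}\big].
\]
The first estimate says that the desired bound holds at every scale at which $Q$ is small.

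\begin{prop}\label{prop:round}
For $0<s<\pi/2$ we have $\big(1-CR(s)\big)\beta s\le R(s)+CQ(s)$.
\end{prop}

The second estimate bounds $Q$ by subadditivity defects.

\begin{prop}\label{prop:gadget}
There are a universal $s_0\in(0,\pi/16]$ and smooth functions $\theta_1,\ldots,\theta_6$ on $(0,s_0]$, independent of $f$, such that $s\le\theta_j(s)\le4s$, $s\theta_j'(s)\ge\theta_j(s)/2$, and
\[
Q(s)\le\sum_{j=1}^6\Big(2R\big(\theta_j(s)\big)-R\big(2\theta_j(s)\big)\Big)+R(Cs^2).
\]
\end{prop}

\begin{proof}[Proof of~\eqref{eq:main}]
We may assume that $R(t)\le\beta t$, and that $\beta t$ is smaller than a suitable universal constant. Put $\sigma_0=\sqrt{t/\beta}$, so that
\[
\beta\sigma_0=t/\sigma_0=\sqrt{\beta t}.
\]
For $\sigma_0\le s\le s_0$ we have $t\le s$ and $t\le\beta s^2$. Hence~\eqref{eq:sub} and $\beta\ge1/\pi$ give $R(s)\le2\beta s$ and $R(Cs^2)\le C\beta^2s^2$.

Consider the relative deficit $d(s)=1-R(s)/(\beta s)$. It satisfies $d\le1$ and
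\[
d(2\theta)-d(\theta)=\frac{2R(\theta)-R(2\theta)}{2\beta\theta}\ge0 .
\]
The two propositions therefore combine to
\begin{equation}\label{eq:d}
d(s)\le C\beta s+C\sum_{j=1}^6\Big(d\big(2\theta_j(s)\big)-d\big(\theta_j(s)\big)\Big)\qquad(\sigma_0\le s\le s_0).
\end{equation}
Let $D(\sigma)=\int_\sigma^{2\sigma}d(s)\,ds/s$, and note that $D\le1$. For $\sigma_0\le\sigma\le s_0/2$, integrate~\eqref{eq:d} over $[\sigma,2\sigma]$ with respect to $ds/s$. The summands are nonnegative, $\theta_j$ maps $[\sigma,2\sigma]$ into $[\sigma,8\sigma]$, and $ds/s\le2\,d\theta_j/\theta_j$. Thus
\[
D(\sigma)\le C\beta\sigma+C\int_\sigma^{8\sigma}\big(d(2\theta)-d(\theta)\big)\frac{d\theta}\theta
=C\beta\sigma+C\big(D(8\sigma)-D(\sigma)\big).
\]
Rearranging, $D(\sigma)\le\lambda D(8\sigma)+C\beta\sigma$ for a universal $\lambda\in[1/2,1)$.

Let $N$ be the largest integer with $8^N\beta\sigma_0\le s_0/(2\pi)$. Then $8^N\sigma_0\le s_0/2$, and $N$ iterations give
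\[
D(\sigma_0)\le\lambda^N+C\beta\sigma_0\sum_{i<N}(8\lambda)^i\le C\lambda^N\le C(\beta t)^a,
\]
where $a=\frac12\log_8(1/\lambda)\le\frac16$. So some $s\in[\sigma_0,2\sigma_0]$ has $d(s)\le C(\beta t)^a$. Since $t/s\le\sqrt{\beta t}$, a final use of~\eqref{eq:sub} yields
\[
R(t)\ge\frac{t}{s+t}R(s)=\frac{1-d(s)}{1+t/s}\,\beta t\ge\big(1-C(\beta t)^a\big)\beta t.\qedhere
\]
\end{proof}

\section{Proofs of the two estimates}\label{sec:estimates}

We begin with the configuration of points.

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
Give each unit vector $u\in\R^4$ the random label $\ell(u)=f\big(\sum_{i=0}^3u_iG_i\big)$. If $u,v$ are at angle $\theta\le\pi/2$, then $\P[\ell(u)\ne\ell(v)]=R(\theta)$.

Let $v\star u=2\langle u,v\rangle v-u$ be the reflection of $u$ through $v$. It is at angle $\theta$ from $v$ and at angle $2\theta$ from $u$. Call the pair $(u,v)$ \emph{bad} if $\ell(u)\ne\ell(v)$ and $\ell(v)\ne\ell(v\star u)$. The indicator of this event is at most
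\[
\1_{\ell(u)\ne\ell(v)}+\1_{\ell(v)\ne\ell(v\star u)}-\1_{\ell(u)\ne\ell(v\star u)},
\]
so for $\theta\le\pi/4$ its probability is at most $2R(\theta)-R(2\theta)$. If $(u,v)$ is not bad and $\ell(u)\ne\ell(v)$, then $\ell(v\star u)=\ell(v)$.

Let $u_l=\sqrt{\cos s}\,e_0+\sqrt{1-\cos s}\,e_l$ for $l=1,2,3$, as in~\eqref{eq:triple}, and define
\[
\begin{array}{lll}
v_1=u_1\star u_3,&\quad v_2=v_1\star u_3,&\quad v_3=u_2\star v_2,\\[2pt]
w_1=u_1\star u_2,&\quad w_2=w_1\star u_3,&\quad w_3=u_3\star w_2 .
\end{array}
\]
Suppose that $u_1,u_2,u_3$ have distinct labels and that none of the six pairs used here is bad. Then $v_1,v_2,w_1,w_2$ all have the label of $u_1$. Consequently $v_3$ has the label of $u_2$ and $w_3$ has the label of $u_3$, so $\ell(v_3)\ne\ell(w_3)$.

It remains to compute the angles. All these vectors depend analytically on $s$ and have the form $e_0+su'+O(s^2)$. We have $u_l'=e_l/\sqrt2$ and $(v\star u)'=2v'-u'$. Hence
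\[
v_2'=4u_1'-3u_3',\qquad w_2'=4u_1'-2u_2'-u_3',\qquad v_3'=w_3'=-4u_1'+2u_2'+3u_3'.
\]
So $v_3$ and $w_3$ are at angle $O(s^2)$, and their labels differ with probability at most $R(Cs^2)$.

The angles $\theta_j(s)$ of the six pairs are analytic in $s$. Two of them equal $s$, and the other four have derivatives $2,\sqrt{13},\sqrt3,2\sqrt3$ at $s=0$. They therefore have the stated properties for small $s$, and a union bound finishes the proof.
\end{proof}

Let $\Per(B)$ denote the Gaussian perimeter of a set. The perimeter of a partition is half the sum of the perimeters of its sets. We use the Gaussian multi-bubble theorem of Milman and Neeman~\cite[Thm.~1.1]{MN}:
\begin{quote}
\emph{If $2\le q\le n+1$, then among partitions of $\R^n$ into $q$ sets of prescribed positive Gaussian measures, the perimeter is minimized by the Voronoi cells of $q$ equidistant points.}
\end{quote}
When $n\ge q$, these cells are, after a rotation, $\Omega_i=\{x:x_i+b_i=\max_{l\le q}(x_l+b_l)\}$ for some $b\in\R^q$. Their interfaces have unit normals $(e_i-e_l)/\sqrt2$, so the divergence theorem gives
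\begin{equation}\label{eq:green}
\sum_i\int_{\Omega_i}x_i\,d\gamma_n=\sqrt2\,\Per(\Omega_1,\ldots,\Omega_q).
\end{equation}
In particular, the standard simplex partition has perimeter $m_k/\sqrt2$.

We also need a way to adjust measures. Let $\Delta_k$ be the set of probability vectors in $\R^k$. Suppose that $h:\R^n\to\Delta_k$ has Gaussian mean $v$, and that $v'\in\Delta_k$ satisfies $\eta=\frac12\|v-v'\|_1>0$. Define
\begin{equation}\label{eq:thin}
h_i'=\kappa_ih_i+\frac{(v_i'-v_i)_+}{\eta}\sum_j(1-\kappa_j)h_j,\qquad \kappa_j=\min\{1,v_j'/v_j\},
\end{equation}
with $\kappa_j=1$ if $v_j=0$. Then $h'$ takes values in $\Delta_k$, has mean $v'$, and satisfies $\E\|h-h'\|_1\le2\eta$.

\begin{lemma}\label{lem:bubble}
Every partition $B_0,\ldots,B_k$ of $\R^n$ has perimeter at least $(1-2\eta)m_k/\sqrt2$, where $\eta=\sum_{i=1}^k\big(1/k-\gamma_n(B_i)\big)_+$.
\end{lemma}

\begin{proof}
Merging $B_0$ into $B_1$ increases neither the perimeter nor $\eta$. Multiplying all the sets by $\R^k$ changes neither. So assume that $B_0=\emptyset$ and $n\ge k$. We may also assume $\eta<1/2$, so that at least two of the measures $v_i'=\gamma_n(B_i)$ are positive.

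Apply the multi-bubble theorem to the sets of positive measure, and let $\Omega_i$ be the resulting cells. By their definition, they maximize $\sum_i\int x_ih_i'\,d\gamma_n$ over all $h':\R^n\to\Delta_k$ of mean $v'$. By~\eqref{eq:green}, it suffices to find one such $h'$ for which this sum is at least $(1-2\eta)m_k$.

Let $h_j$ be the indicator of the $j$th set of the standard simplex partition. Then $\int x_jh_j\,d\gamma_n=m_k/k$, and $\int x_ih_j\,d\gamma_n=-m_k/(k(k-1))$ for $i\ne j$. If $\eta=0$ take $h'=h$. Otherwise the function~\eqref{eq:thin} gives the sum $(1-\eta)m_k-\eta m_k/(k-1)\ge(1-2\eta)m_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
We construct a random partition of small perimeter and apply Lemma~\ref{lem:bubble} to it.

\smallskip\noindent\textbf{(Step (i)) Smoothing.} In the notation of~\eqref{eq:triple}, let $g_i(z)$ be the probability that $f(X_1)=i$ given $G_0=z$. Let $q(z)$ be the probability that $f(X_1),f(X_2),f(X_3)$ are distinct given $G_0=z$. These are smooth functions with values in $(0,1)$, and
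\[
R(s)=\int\sum_ig_i(1-g_i)\,d\gamma_n,\qquad Q(s)=\int q\,d\gamma_n .
\]
Put $L=\sqrt{\cos s/(1-\cos s)}$. Since $\cos s\le\cos^2(s/2)$, we have $L\le\cot(s/2)/\sqrt2\le\sqrt2/s$.

Let $\Phi$ be the standard Gaussian distribution function and $I=\Phi'\circ\Phi^{-1}$. Differentiating the Gaussian density gives
\[
\nabla g_i(z)=L\,\E\big[G_1\1_{f(X_1)=i}\,\big|\,G_0=z\big].
\]
The same formula holds for $q$, with $G_1+G_2+G_3$ in place of $G_1$ and the corresponding event. Half-spaces have the longest Gaussian moment among sets of given measure. Hence, as in~\cite{BL},
\begin{equation}\label{eq:grad}
|\nabla g_i|\le L\,I(g_i),\qquad|\nabla q|\le\sqrt3L .
\end{equation}

Define
\[
W(u)=\sqrt\pi\int_0^u\frac{y(1-y)}{I(y)}\,dy\qquad(0\le u\le1).
\]
Since $\int_\R\Phi(1-\Phi)=1/\sqrt\pi$ and $I(y)=I(1-y)$, we have $W(u)+W(1-u)=1$. Concavity of $I$ gives $I(y)\ge\sqrt{2/\pi}\min\{y,1-y\}$, so $0\le W'\le3$. Introduce the positive weights
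\[
x_i=W(g_i)\quad(1\le i\le k),\qquad x_0=q^2,\qquad\Lambda=\sum_{i=0}^kx_i .
\]
By~\eqref{eq:grad},
\begin{equation}\label{eq:gradx}
|\nabla x_i|\le\sqrt\pi L\,g_i(1-g_i)\quad(1\le i\le k),\qquad|\nabla x_0|\le4Lq .
\end{equation}

\smallskip\noindent\textbf{(Step (ii)) Pointwise estimates.} Fix $z$ and order the labels so that $g_1\ge g_2\ge\cdots\ge g_k$. Put $r=1-g_1$ and $\tau=1-g_1-g_2$, so that $\tau\le r$. Given $G_0=z$, the second label differs from the first with probability at least $r$. The third then differs from both with probability at least $\tau$. Also, one of any three distinct labels lies outside $\{1,2\}$. Thus
\begin{equation}\label{eq:rq}
r\tau\le q\le3\tau,\qquad r\le\sum_ig_i(1-g_i)\le2r .
\end{equation}
Since $x_1=1-W(g_2+\tau)$, we have
\[
\sum_{i=1}^kx_i-1=\sum_{i\ge3}W(g_i)-\big(W(g_2+\tau)-W(g_2)\big)\in[-3\tau,3\tau].
\]
Hence $|\Lambda-1|\le6\tau$. Moreover $\Lambda\ge c$: if $\tau\le1/6$ then $\Lambda\ge1/2$, and otherwise $x_0\ge\tau^4\ge6^{-4}$. It follows that
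\begin{equation}\label{eq:Lambda}
\frac{\Lambda-x_i}{\Lambda^2}\le1-x_i+C\tau\qquad(1\le i\le k).
\end{equation}

Next let $\chi(u)=(1-u)\big(\frac12-W(u)\big)$. This function is $4$-Lipschitz, and $u\chi(u)$ changes sign under $u\mapsto1-u$. Since $r=\sum_{i\ge2}g_i$, we get
\begin{equation}\label{eq:chi}
\sum_{i=1}^kg_i(1-g_i)\Big(\frac12-x_i\Big)=\sum_{i\ge2}g_i\big(\chi(g_i)-\chi(r)\big)\le4\sum_{i\ge2}g_i(r-g_i)\le8r\tau .
\end{equation}
Combining~\eqref{eq:gradx}--\eqref{eq:chi},
\begin{equation}\label{eq:density}
\sum_{i=0}^k|\nabla x_i|\,\frac{\Lambda-x_i}{\Lambda^2}\le\sqrt\pi L\Big(\frac12\sum_{i=1}^kg_i(1-g_i)+Cq\Big).
\end{equation}
We also record that $\Lambda-x_1\le3r+q^2\le6r$, and so
\begin{equation}\label{eq:agree}
1-\sum_{i=1}^k\frac{g_ix_i}\Lambda\le r+\frac{\Lambda-x_1}\Lambda\le C\sum_{i=1}^kg_i(1-g_i).
\end{equation}

\smallskip\noindent\textbf{(Step (iii)) Rounding.} Let $\xi_0,\ldots,\xi_k$ be independent exponential variables of mean one, independent of everything else. Let $B_i$ be the set of points $z$ at which $\xi_j/x_j(z)$ is uniquely minimized by $j=i$. Almost surely these sets partition $\R^n$ up to a null set, and $\P[z\in B_i]=x_i(z)/\Lambda(z)$.

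We can write $B_i=\{h_i>\xi_i\}$, where $h_i=x_i\min_{j\ne i}\xi_j/x_j$ is locally Lipschitz and does not depend on $\xi_i$. The coarea formula gives
\[
\E\Per(B_i)=\E\int e^{-h_i}|\nabla h_i|\,d\gamma_n .
\]
At a fixed point $z$, the minimum in the definition of $h_i$ is exponential with rate $\Lambda-x_i$. The minimizing index $J$ is independent of it, and equals $j$ with probability $x_j/(\Lambda-x_i)$. Furthermore $\nabla h_i=h_i\nabla\log(x_i/x_J)$ and $\E[h_ie^{-h_i}]=x_i(\Lambda-x_i)/\Lambda^2$. Therefore
\[
\E\Per(B_0,\ldots,B_k)=\int\sum_{i<j}\frac{|x_j\nabla x_i-x_i\nabla x_j|}{\Lambda^2}\,d\gamma_n .
\]
The integrand is at most the left side of~\eqref{eq:density}. As $L\le\sqrt2/s$, we obtain
\begin{equation}\label{eq:per}
\E\Per(B_0,\ldots,B_k)\le\sqrt{\frac\pi2}\cdot\frac{R(s)+CQ(s)}s .
\end{equation}

Because $f$ is balanced, the quantity $\eta$ of Lemma~\ref{lem:bubble} is at most the probability, given $\xi$, that $G_0\notin B_{f(X_1)}$. Hence $\E\eta\le CR(s)$ by~\eqref{eq:agree}. Lemma~\ref{lem:bubble} now shows that the left side of~\eqref{eq:per} is at least $(1-CR(s))m_k/\sqrt2$. This proves the proposition.
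\end{proof}

\section{The algorithm}\label{sec:alg}

We first estimate the probability that the largest coordinate of a Gaussian vector changes along a path. Below, $\|\cdot\|_F$ is the Frobenius norm, $\Pi$ is the orthogonal projection of $\R^j$ onto $\1^\perp$, and $G$ has law $\gamma_N$. A \emph{frame} is an $N\times j$ matrix with orthonormal columns, where $j\ge2$. For frames $U,V$ let
\[
\Psi(U,V)=\P\Big[\argmax_i(U^TG)_i\ne\argmax_i(V^TG)_i\Big].
\]

\begin{lemma}\label{lem:path}
Let $(E_s)_{0\le s\le1}$ be a $C^1$ path of frames. Write $\dot E_s=E_sA_s+N_s$, where $A_s=E_s^T\dot E_s$ is antisymmetric and $E_s^TN_s=0$. Then
\[
\Psi(E_0,E_1)\le\frac{\beta_j}{\sqrt{j-1}}\int_0^1\big(\|N_s\Pi\|_F+C\|A_s\|_F\big)\,ds .
\]
\end{lemma}

\begin{proof}
The vector $Z_s=E_s^TG$ has law $\gamma_j$. Its derivative is $\dot Z_s=A_s^TZ_s+N_s^TG$, and the last term is independent of $Z_s$.

Let $\psi_i(z)=\min\{1,(z_i-\max_{l\ne i}z_l)_+/\delta\}$. We have
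\[
\frac12\sum_i\E|\psi_i(Z_1)-\psi_i(Z_0)|\le\frac12\int_0^1\sum_i\E\big|\langle\nabla\psi_i(Z_s),\dot Z_s\rangle\big|\,ds .
\]
As $\delta\to0$, the left side tends to $\Psi(E_0,E_1)$. The right side tends to an integral over the interfaces $F_{il}=\{z_i=z_l=\max_rz_r\}$, with normals $n_{il}=(e_i-e_l)/\sqrt2$. By~\eqref{eq:green} these congruent interfaces have total Gaussian area $m_j/\sqrt2$. Hence
\begin{equation}\label{eq:rice}
\Psi(E_0,E_1)\le\frac{m_j}{\sqrt2}\int_0^1\E\big|\langle N_sn_{il},G\rangle+\langle A_sn_{il},z\rangle\big|\,ds ,
\end{equation}
where $\{i,l\}$ is a uniformly random pair and $z$ follows the normalized Gaussian area measure on $F_{il}$.

The average of $n_{il}n_{il}^T$ is $\Pi/(j-1)$. So
\[
\E|\langle N_sn_{il},G\rangle|\le\sqrt{2/\pi}\,\frac{\|N_s\Pi\|_F}{\sqrt{j-1}},
\]
which gives the first term of the lemma.

For the second term, take $\{i,l\}=\{1,2\}$ and put $A=A_s$ and $b=An_{12}$. By antisymmetry, $b_1=b_2=-A_{12}/\sqrt2$. Write
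\[
b=b^0+\kappa\1+(b_1-\kappa)(e_1+e_2),
\]
where $\kappa$ is the average of $b_3,\ldots,b_j$, and $\kappa=0$ if $j=2$. Then $|\kappa|\le C|b|/\sqrt j$. The vector $b^0$ is supported on the coordinates $3,\ldots,j$, has sum zero, and satisfies $|b^0|\le|b|$.

The set $F_{12}$ is a cone of dimension $j-1$, so $\E|z|^2=j-1$. It is invariant under translation along $\1$, so $\E\langle\1,z\rangle^2=j$. If $b^0\ne0$ then $j\ge4$, and exchangeability of $z_3,\ldots,z_j$ gives
\[
\E\langle b^0,z\rangle^2=\tfrac12|b^0|^2\,\E(z_3-z_4)^2\le4|b|^2 .
\]
Altogether $\E|\langle b,z\rangle|\le C(|b|+\sqrt j\,|A_{12}|)$. By Cauchy--Schwarz, the average of this bound over all pairs is at most $C\|A\|_F/\sqrt{j-1}$.
\end{proof}

Take $j=k$, and let $E_s$ consist of the two blocks $\cos(st)I_k$ and $\sin(st)I_k$. Then $A_s=0$ and $\|N_s\Pi\|_F=t\sqrt{k-1}$. Lemma~\ref{lem:path} gives $R_f(t)\le\beta_kt$ for the standard simplex, which completes the proof of Theorem~\ref{thm:main}.

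\begin{lemma}\label{lem:frames}
Let $U,V$ be frames, $K=U^TV$, $T=\tr(I_j-K)$ and $0<\eta\le1/4$. If $\|I_j-K\|_{\rm op}\le2\eta$ and $\|K-K^T\|_F\le2\sqrt{\eta T}$, then
\[
\Psi(U,V)\le(1+C\sqrt\eta)\,c_j\sqrt{T/j}.
\]
\end{lemma}

\begin{proof}
Let $H=V-U$ and $\Gamma=H^TH=2I_j-K-K^T$. Then $\|H\|_F^2=2T$ and $\|\Gamma\|_{\rm op}\le4\eta$. The matrix $M_s=U+sH$ satisfies
\[
M_s^TM_s=I_j-s(1-s)\Gamma,\qquad M_s^TH=\tfrac12(K-K^T)+(s-\tfrac12)\Gamma .
\]
Put $B_s=(I_j-s(1-s)\Gamma)^{-1/2}$, so that $\|B_s\|_{\rm op}\le1+\eta$. Then $E_s=M_sB_s$ is a path of frames from $U$ to $V$.

We have $A_s=B_sM_s^THB_s+B_s^{-1}\dot B_s$. This matrix is antisymmetric, whereas functions of $\Gamma$ are symmetric. Hence $A_s=\frac12B_s(K-K^T)B_s$. Also $N_s=(I_N-E_sE_s^T)HB_s$. Therefore $\|A_s\|_F\le2\sqrt{\eta T}$ and $\|N_s\Pi\|_F\le(1+\eta)\sqrt{2T}$. Apply Lemma~\ref{lem:path}, noting that $\beta_j\sqrt{2T/(j-1)}=c_j\sqrt{T/j}$.
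\end{proof}

\begin{lemma}\label{lem:mono}
The sequence $(c_j)_{j\ge2}$ is nondecreasing.
\end{lemma}

\begin{proof}
Cauchy--Schwarz gives $I(u)\le\sqrt{1-u}$, and also
\[
m_j=\int_0^1\Phi^{-1}(u)(ju^{j-1}-1)\,du\le\frac{j-1}{\sqrt{2j-1}} .
\]
By Jensen's inequality for the density proportional to $u^j(1-u)$,
\[
m_{j+1}-m_j=\int_0^1\frac{u^j(1-u)}{I(u)}\,du\ge\int_0^1\frac{u^j(1-u)}{\sqrt{1-u}}\,du\ge\frac{\sqrt{(j+3)/2}}{(j+1)(j+2)}\ge\frac{m_j}{2(j^2-1)} .
\]
Hence $m_{j+1}^2\ge m_j^2\,j^2/(j^2-1)$, which is the inequality $c_{j+1}\ge c_j$.
\end{proof}

\subsection{The relaxation and its rounding}
The semidefinite program has vectors $u_1,\ldots,u_k\in\R^N$ for each variable $x_u$. We require that $u_1,\ldots,u_k$ be orthogonal, that $\sum_iu_i$ be one and the same unit vector for all $u$, and that $\langle u_i,v_l\rangle\ge0$ for all $u,v,i,l$. The program minimizes the average, over the constraints $e$ given by $\pi(x_u)=x_v$, of
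\[
\e_e=1-\sum_i\langle u_i,v_{\pi(i)}\rangle .
\]
Every assignment gives a feasible solution, so the optimum is at most $\e$. As usual, we disregard the arbitrarily small error made in solving the program.

For $\theta\in(0,1)$ let $S_\theta(u)=\{i:|u_i|^2>\theta\}$. The rounding uses a Gaussian vector $G$ and independent uniform samples $(\theta_1,r_1),(\theta_2,r_2),\ldots$ from $(0,1)\times[k]$, shared by all the variables. For each $u$, take the first sample $(\theta,r)$ that lies in
\[
Y_u=\{(\theta,r):r\le|S_\theta(u)|\},
\]
and set
\[
x_u=\argmax_{i\in S_\theta(u)}\Big\langle G,\frac{u_i}{|u_i|}\Big\rangle .
\]
Let $\nu$ be the product of Lebesgue measure and counting measure. Then $\nu(Y_u)=\sum_i|u_i|^2=1$, so each variable inspects $k$ samples on average.

\begin{proof}[Proof of Theorem~\ref{thm:UG}\textup{(i)}]
Fix a constraint $e$, and relabel the vectors of $v$ so that $\pi$ is the identity. The nonnegative matrix $\mu_{il}=\langle u_i,v_l\rangle$ has row sums $p_i=|u_i|^2$ and column sums $q_l=|v_l|^2$. Put
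\[
\delta_i=p_i+q_i-2\mu_{ii}=\sum_{l\ne i}(\mu_{il}+\mu_{li}).
\]
Then $\sum_i\delta_i=2\e_e$ and $|p_i-q_i|\le\delta_i$.

Fix $\eta\in(0,1/4]$, and call $i$ \emph{good} if $\min\{p_i,q_i\}>0$ and $\delta_i\le\eta\min\{p_i,q_i\}$. Every other $i$ has $\max\{p_i,q_i\}\le2\delta_i/\eta$. Let $S_\theta$ be the set of good labels in $S_\theta(u)\cap S_\theta(v)$. Then
\begin{equation}\label{eq:discard}
\int_0^1|S_\theta(u)\smallsetminus S_\theta|\,d\theta\le\frac{4\e_e}\eta ,
\end{equation}
and likewise for $v$. Let $U_\theta$ and $V_\theta$ be the matrices with columns $u_i/|u_i|$ and $v_i/|v_i|$ for $i\in S_\theta$. Write $\Psi_\theta=\Psi(U_\theta,V_\theta)$, with $\Psi_\theta=0$ if $|S_\theta|\le1$.

The first sample in $Y_u\cup Y_v$ is uniform on this set, whose $\nu$-measure is at least $1$. It lies outside $Y_u\cap Y_v$ with probability at most $\nu(Y_u\triangle Y_v)\le\sum_i|p_i-q_i|\le2\e_e$. Otherwise $u$ and $v$ use the same level $\theta$. In that case $x_u$ is uniform on $S_\theta(u)$ and $x_v$ is uniform on $S_\theta(v)$, so they differ with probability at most
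\[
\frac{|S_\theta(u)\smallsetminus S_\theta|}{|S_\theta(u)|}+\frac{|S_\theta(v)\smallsetminus S_\theta|}{|S_\theta(v)|}+\Psi_\theta .
\]
Multiply this by $\min\{|S_\theta(u)|,|S_\theta(v)|\}$ and integrate over $\theta$. Using~\eqref{eq:discard}, we get
\begin{equation}\label{eq:fail}
\P[x_u\ne x_v]\le\frac{14\e_e}\eta+\int_0^1|S_\theta|\Psi_\theta\,d\theta .
\end{equation}

We check the hypotheses of Lemma~\ref{lem:frames}. The matrix $K=U_\theta^TV_\theta$ has entries $K_{il}=\mu_{il}/\sqrt{p_iq_l}$. Let $T_\theta=\sum_{i\in S_\theta}(1-K_{ii})$, and let $K^\circ$ be the off-diagonal part of $K$. Since the labels are good,
\[
0\le1-K_{ii}\le\frac{\delta_i}{2\sqrt{p_iq_i}}\le\frac\eta2,\qquad\sum_lK^\circ_{il}\sqrt{q_l}\le\eta\sqrt{p_i},\qquad\sum_iK^\circ_{il}\sqrt{p_i}\le\eta\sqrt{q_l}.
\]
The Schur test gives $\|K^\circ\|_{\rm op}\le\eta$, so $K$ is within $2\eta$ of the identity in operator norm. Two uses of the arithmetic-geometric mean inequality give
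\[
\sum_{i,l}K^\circ_{il}\le\frac12\sum_{\substack{i,l\in S_\theta\\ i\ne l}}\Big(\frac{\mu_{il}}{p_i}+\frac{\mu_{il}}{q_l}\Big)\le\sum_{i\in S_\theta}\Big(1-\frac{\mu_{ii}}{2p_i}-\frac{\mu_{ii}}{2q_i}\Big)\le T_\theta .
\]
The entries of $K^\circ$ lie in $[0,\eta]$, so $\|K-K^T\|_F\le2\|K^\circ\|_F\le2\sqrt{\eta T_\theta}$.

Lemmas~\ref{lem:frames} and~\ref{lem:mono} now give
\[
|S_\theta|\Psi_\theta\le(1+C\sqrt\eta)\,c_k\sqrt{|S_\theta|\,T_\theta}.
\]
We have $\int_0^1|S_\theta|\,d\theta\le1$ and
\[
\int_0^1T_\theta\,d\theta=\sum_{i\text{ good}}\min\{p_i,q_i\}\Big(1-\frac{\mu_{ii}}{\sqrt{p_iq_i}}\Big)\le\sum_i\big(\sqrt{p_iq_i}-\mu_{ii}\big)\le\e_e .
\]
By Cauchy--Schwarz, \eqref{eq:fail} becomes
\[
\P[x_u\ne x_v]\le\frac{14\e_e}\eta+(1+C\sqrt\eta)\,c_k\sqrt{\e_e}.
\]
Average over $e$, use the concavity of the square root, and take $\eta=\e^{1/3}$. Since $c_k\ge2/\pi$, this proves the claim for $\e\le1/64$. For larger $\e$ it is trivial once $C$ is large.
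\end{proof}

\section{Low influence functions and hardness}\label{sec:hard}

Let $\rho=\cos t\in[0,1)$. For a $\Delta_k$-valued function $h$ put $\Stab_\rho(h)=\E\langle h(x),h(y)\rangle$. If $h$ is defined on $\R^n$, then $(x,y)=(X,X\cos t+Y\sin t)$. If $h$ is defined on $\Z_k^M$, then $x$ is uniform and $y$ is obtained by resampling each coordinate with probability $1-\rho$. In the discrete case, the low-degree influences are defined from the Efron--Stein decomposition by
\[
\Inf_i^{\le d}(h)=\sum_{S\ni i,\ |S|\le d}\E|h_S|^2 .
\]

We use the following consequence of the invariance principle~\cite{MOO}, due to Isaksson and Mossel. It is the content of the proof of~\cite[Thm.~1.10]{IM}.
\begin{quote}
\emph{For all $k,\rho$ and $\delta>0$ there are $d$ and $\tau>0$ such that, if $h:\Z_k^M\to\Delta_k$ has $\Inf_i^{\le d}(h)\le\tau$ for all $i$, then for some $n$ there is $\tilde h:\R^n\to\Delta_k$ with $\|\E h-\E\tilde h\|_1\le\delta$ and $|\Stab_\rho(h)-\Stab_\rho(\tilde h)|\le\delta$.}
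\end{quote}
Let $R_*$ denote the right side of~\eqref{eq:main}.

\begin{lemma}\label{lem:discrete}
With $d,\tau$ as above, if $h:\Z_k^M\to\Delta_k$ has mean $\1/k$ and $\Inf_i^{\le d}(h)\le\tau$ for all $i$, then $\Stab_\rho(h)\le1-R_*+3\delta$.
\end{lemma}

\begin{proof}
Applying~\eqref{eq:thin} to $\tilde h$ gives $h':\R^n\to\Delta_k$ of mean $\1/k$ with $\Stab_\rho(h)\le\Stab_\rho(h')+3\delta$.

For $x\in\R^n$, divide $[0,1)$ into consecutive intervals of lengths $h_1'(x),\ldots,h_k'(x)$. For $w\in\R$ and an integer $m\ge1$, let $f_m(x,w)$ be the index of the interval that contains the fractional part of $m\Phi(w)$. This is a balanced partition of $\R^{n+1}$.

A pair of $\rho$-correlated Gaussians has a density. By the Riemann--Lebesgue lemma, the two corresponding fractional parts converge in law to independent uniform variables as $m\to\infty$. Hence $1-R_{f_m}(t)\to\Stab_\rho(h')$, and Theorem~\ref{thm:main} applies.
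\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vote}]
By the central limit theorem, $p$ is the noise sensitivity of the standard simplex at angle $t$. Theorem~\ref{thm:main} and the monotonicity of noise sensitivity give $c\min\{\beta_kt,1\}\le p\le\beta_kt$. If $p$ is below a small universal constant, it follows that $R_*\ge(1-Cp^a)p$, and Lemma~\ref{lem:discrete} gives the claim. For larger $p$ the claim is trivial once $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UG}\textup{(ii)}]
We use the reduction of~\cite{KKMO} and recall its analysis. Choose a rational $\rho$ such that $\e'=(1-\rho)(k-1)/k$ is slightly smaller than $\e$. Then $c_k\sqrt{\e'}\le\beta_kt\le C\sqrt{\e\log k}$.

Start from a bipartite Unique Games instance with alphabet $[M]$ whose value is either at least $1-\eta$ or at most $\eta$. Its constraints require that $\pi_{vw}$ map the label of $w$ to the label of $v$.

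For each $w$, introduce one $\Z_k$-valued variable for every coset of the constant vectors in $\Z_k^M$. An assignment is then a family of functions $F_w:\Z_k^M\to\Z_k$ satisfying $F_w(x+b\1)=F_w(x)+b$. To generate an equation, choose $v$ from a random constraint, two independent random neighbors $w,w'$ of $v$, and a $\rho$-correlated pair $x,y\in\Z_k^M$. Output
\[
F_w(x\circ\pi_{vw})=F_{w'}(y\circ\pi_{vw'}).
\]
This defines an instance of Max-2Lin$(k)$.

If the original value is at least $1-\eta$, let $F_w$ be the coordinate indexed by the label of $w$. This assignment has value at least $1-\e'-2\eta$, which exceeds $1-\e$ for small $\eta$.

Conversely, regard each $F_w$ as taking values in the vertices of $\Delta_k$, and put $h_v(x)=\E_wF_w(x\circ\pi_{vw})$. Each $h_v$ has mean $\1/k$, and the value of the assignment is $\E_v\Stab_\rho(h_v)$. Suppose that this exceeds $1-R_*+4\delta$. By Lemma~\ref{lem:discrete}, at least a $\delta$ fraction of the $v$ have a coordinate $i_v$ with $\Inf^{\le d}_{i_v}(h_v)>\tau$.

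Influences are convex and at most $1$. So at least a $\tau/2$ fraction of the neighbors $w$ of such a $v$ satisfy $\Inf^{\le d}_{\pi_{vw}^{-1}(i_v)}(F_w)\ge\tau/2$. Each $F_w$ has at most $2d/\tau$ coordinates with low-degree influence this large. Label $v$ by $i_v$, and label $w$ by a random one of these coordinates. In expectation this satisfies at least a $\delta\tau^2/(4d)$ fraction of the original constraints. If $\eta$ is smaller than this number, then an original value of at most $\eta$ forces a new value of at most $1-R_*+4\delta$.

Finally, $R_*\ge\big(1-C(\e\log k)^{a/2}\big)c_k\sqrt{\e'}$. Taking $\delta$ and $\e-\e'$ small, and renaming $C$ and $a$, completes the proof.
\end{proof}

\section{Triple junctions}\label{sec:junction}

The error term in~\eqref{eq:main} has a geometric meaning. For a half-space, $R_f$ is linear and $Q$ vanishes. When three sets meet, a short segment can cut across a corner of one of them. It then crosses two interfaces but is counted only once in $R_f$. For the propeller, that is, three $120^\circ$ sectors, the explicit formula for the noise stability (see~\cite{Hei1}) gives
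\[
R_f(t)=\beta_3t-\frac3{4\pi^2}\Big(1-\frac\pi{3\sqrt3}\Big)t^2+O(t^4),
\]
and the quadratic term is the saving at the junction. Hence~\eqref{eq:main} cannot hold with $a>1$.

Propositions~\ref{prop:round} and~\ref{prop:gadget} show that a competing partition cannot collect such savings at all scales at once, since what it gains at one scale is paid for at the finer ones. It would be interesting to know whether~\eqref{eq:main} holds with $a=1$.

\end{document}
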